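\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\makeatletter
\renewcommand\subsubsection{\@startsection{subsubsection}{3}{\z@}%
  {-14pt plus -4pt minus -4pt}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
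\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\supp}{\operatorname{supp}}

\title{Unitary KZB monodromy and Hecke modifications\\ outside the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We integrate the Knizhnik--Zamolodchikov--Bernard equations at unitary non-critical levels on the Hilbert space of half-densities on the moduli stack of parabolic $G$-bundles, for every simple complex group $G$ and in every genus. This yields unitary projective representations of mapping class groups, between which Hecke modifications act as unitary equivalences. On the way, we prove that Schwartz half-densities on the stack are square integrable.
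\end{abstract}

\section{Introduction}

The analytic Langlands correspondence concerns the Hilbert space of square-integrable half-densities on the moduli space of $G$-bundles on a curve, where $G$ is a simple complex group. It predicts that this space decomposes into joint eigenvectors of the Hecke operators and the quantum Hitchin Hamiltonians, labelled by opers with real monodromy; see \cite{Te,EFK1,EFK2,AT}. All these operators come from the affine Lie algebra $\widehat{\fg}$ at the critical level $k=-h^\vee$.

When $\kappa=k+h^\vee$ is not zero, the quadratic Hamiltonians turn into the Knizhnik--Zamolodchikov--Bernard (KZB) connection over the moduli of pointed curves \cite{Fe,BZF}. Abedin, Felder and Windesheim \cite{AFW} raised the question of how much of the critical theory persists. They defined Hecke modifications of conformal blocks at such levels, identified them with insertions of twisted vacuum modules, and showed that they respect the connection. Their results are algebraic.

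An analytic theory at non-critical level has been proposed by Gaiotto and Teschner under the name of quantum analytic Langlands correspondence \cite{GT}. Its states are solutions of the holomorphic and antiholomorphic KZB equations which are single-valued on the moduli of bundles. In genus zero these equations read
\begin{equation}\label{eq:KZ}
\kappa\,\partial_{z_i}\Psi=\sum_{j\ne i}\frac{\Omega_{ij}}{z_i-z_j}\Psi,\qquad
-\bar\kappa\,\partial_{\bar z_i}\Psi=\sum_{j\ne i}\frac{\Omega_{ij}^\dagger}{\bar z_i-\bar z_j}\Psi .
\end{equation}
Here $\Psi$ is a generalized $G$-invariant vector in a tensor product of unitary principal series, $\Omega$ is the Casimir tensor, and $\dagger$ denotes the formal adjoint. The proposal goes back to Witten's quantization of Chern--Simons theory with complex gauge group \cite{Wi}, where parallel transport is supposed to identify the Hilbert spaces of different complex structures.

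Both theories presuppose that this parallel transport exists. The connection is formally unitary and projectively flat. However, its coefficients are unbounded, non-elliptic operators of second order, and for unbounded operators formal identities do not imply integrability \cite{Ne}. Projective flatness of Witten's connection was proved in \cite{AG}, and formal large level expansions were studied in \cite{AMal}. As far as we know, the transport itself has been constructed only for closed surfaces of genus one, where the operators have constant coefficients \cite{Wi,AMar,AMR}.

In this paper, we construct it for every simple $G$ and every hyperbolic surface with at least one marked point, and also for closed surfaces in the coprime case of $\mathrm{PGL}_n$. Theorem \ref{thm:main} states that every square-integrable initial value extends to a unique solution on Teichm\"uller space and that the resulting transport is unitary. In particular, we obtain unitary projective representations of mapping class groups. In Theorem \ref{thm:hecke}, we show that Hecke modifications at the marked points induce unitary equivalences between them. They therefore depend on each weight only through its orbit under the extended affine Weyl group at level $\kappa$. We do not treat the remaining closed surfaces, and we do not prove the conjecture of \cite{GT} that Verlinde line operators generate a basis.

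The equations are imposed on the whole moduli stack, including the unstable bundles. For this we need to know that Schwartz half-densities on the stack are square integrable. This is a conjecture of Braverman and Kazhdan \cite{BK}, established by Kazhdan and Polishchuk for $\mathrm{PGL}_2$ on $\mathbb{P}^1$ over non-archimedean fields \cite{KP}. We prove it for all $G$ and all hyperbolic pointed curves in Theorem \ref{thm:L2}. The second ingredient is an energy estimate. The properness of the Hitchin map provides semiclassical cut-offs which almost commute with the connection, and these prevent mass from arriving from infinity. The estimate is in the spirit of Chernoff's finite propagation argument \cite{Ch}, and treating the times as additional variables follows Howland \cite{Ho}.

Section \ref{sec:background} collects what we need about moduli of bundles and Higgs bundles, and Section \ref{sec:KZB} sets up the Hilbert spaces and the connection. Square integrability is proved in Section \ref{sec:L2} and the main results in Section \ref{sec:results}. Section \ref{sec:explicit} makes them explicit for $\mathrm{PGL}_2(\bC)$ on $\mathbb{P}^1$.

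\section{Background}\label{sec:background}

Let $G$ be a connected simple complex algebraic group, with maximal torus and Borel subgroup $H\subset B$, Weyl group $W$, character lattice $\Lambda$ and cocharacter lattice $\Lambda^\vee$. We identify $\fh$ with $\fh^*$ by the invariant form $(\,,)$ for which long roots have square length $2$. We put $\cK=\bC(\!(t)\!)$ and fix $g,N\ge0$ with $2g-2+N>0$.

\subsection{Moduli of parabolic bundles}

\subsubsection{The stack.}
We denote by $\Bun\to\mathcal M_{g,N}$ the stack of smooth pointed curves $(X,z_1,\dots,z_N)$ with a $G$-bundle $E$ and reductions to $B$ at the $z_j$. We fix a central extension $\widehat G$ of $G(\cK)$ of level $k_0>0$ and the corresponding line bundle $\cL$ on the stack of $G$-bundles. The choice $\cL=\det R\Gamma(X,\ad E)^{-1}$, with $k_0=2h^\vee$, is always available. For simply connected $G$ one may take $k_0=1$.

\subsubsection{Charts.}\label{sec:charts}
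Let $\mathfrak B$ be an open substack of finite type in the stack of $G$-bundles over $\mathcal M_{g,N}$. It will always be taken sufficiently large. Over a small enough affine variety $T$, \'etale over $\mathcal M_{g,N}$, choose further disjoint sections $z_{N+1},\dots,z_r$ of the curve and formal coordinates at all the $z_j$. Let $Y_0\to T$ classify bundles in $\mathfrak B$ with trivializations of their fibers at $z_1,\dots,z_r$. For large $r$, this is a quasi-projective variety, smooth over $T$. The group $\bG=G^r$ acts on
\begin{equation}
Y=Y_0\times(G/B)^N,
\end{equation}
and the quotient stack $Y/\bG$ is the part of $\Bun|_T$ lying over $\mathfrak B$. We call $Y$ a \emph{chart}.

\subsection{Higgs bundles}

\subsubsection{The Hitchin map.}\label{sec:hitchin}
A vertical covector of $Y_0$ is a section $\varphi$ of $\ad E\otimes K_X(z_1+\dots+z_r)$. Let $c_1,\dots,c_{\operatorname{rk}G}$ be homogeneous generators of $\bC[\fg]^G$. The coefficients of the $c_i(\varphi)$ are $\bG$-invariant, Poisson commuting functions on $T^*(Y_0/T)$; see \cite[Section 2.4]{BD} and \cite{BKV}. Each $c_i(\varphi)$ lies in a vector bundle over $T$, on which we choose a Hermitian metric. This defines a function
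\begin{equation}
\beta=\sum_i\|c_i(\varphi)\|^2\quad\text{on }T^*(Y/T),\qquad\text{with}\quad \beta(\zeta/Q)\le Q^{-2}\beta(\zeta)\ \text{ for }Q\ge1 .
\end{equation}
Let $Z\subset T^*(Y/T)$ be the zero set of the moment map of $\bG$. The stack $Z/\bG$ classifies parabolic Higgs bundles: $\varphi$ has poles only at $z_1,\dots,z_N$, with residues in the nilradicals of the given Borel subalgebras.

\subsubsection{Stability.}\label{sec:stability}
Let $\fp\subset\ad E$ be the sheaf of infinitesimal automorphisms of a parabolic bundle. A reduction of $E$ to a maximal parabolic subgroup defines a filtration $\fp_{\ge j}$ by the weights of the primitive dominant central cocharacter of the Levi subgroup. The integer
\[
d=\sum_j j\,\chi(\gr_j\fp)
\]
is a positive multiple of the parabolic degree of the reduction for the stability weights $\rho/h^\vee$, where $\rho$ is the half-sum of positive roots. If $N\ge1$, we move these weights to nearby generic rational ones, so that $d$ changes by less than $1$ and is never zero. A Higgs bundle is \emph{stable} if the resulting number is negative for all reductions compatible with $\varphi$. Stable Higgs bundles form a bounded family, so we may assume that $\mathfrak B$ contains their underlying bundles. They form an open subset $Z^s\subset Z$, invariant under $\bG$ and under scaling. Its intersection with the zero section is the locus $Y^s$ of stable bundles, on which $\bG$ acts properly.

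The set $Y^s$ is dense in each fiber $Y_\tau$. Indeed, suppose that the reductions of some type dominate a component. By generic smoothness, a general one satisfies $H^1(\fp/\fp_{\ge0})=0$, so $\chi(\fp/\fp_{\ge j})\ge0$ for all $j\le0$. Summing gives $\sum_{j>0}j\chi(\gr_{-j}\fp)\ge0$. Since
\[
\chi(\gr_j\fp)+\chi(\gr_{-j}\fp)=-(2g-2+N)\operatorname{rk}\gr_j\fp\qquad(j\neq0),
\]
we get $d\le-1$. There are countably many types, so a very general bundle is stable.

\subsubsection{Properness.}\label{sec:proper}
In Section \ref{sec:results} we make the following assumption.
\begin{itemize}
\item[(A)] Either $N\ge1$, or $G=\mathrm{PGL}_n$ and we keep only the bundles of degree prime to $n$.
\end{itemize}
Then every semistable Higgs bundle is stable. The stack of stable Higgs bundles is therefore separated, has finite stabilizers, and is proper over the Hitchin base. For this theorem see \cite{Fa,Si}, and \cite{Yo}, \cite[Theorem 13]{BKV} in the parabolic case. For rational weights, parabolic objects are equivariant objects on a Galois cover \cite{BS}, which reduces the statement for families of curves to the one in \cite{Si}. We use it in the following form.
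\begin{itemize}
\item[(P)] The group $\bG$ acts properly on $Z^s$ with finite stabilizers. For each $c$, the quotient $\{\zeta\in Z^s\mid\beta(\zeta)\le c\}/\bG$ is proper over $T$.
\end{itemize}

\section{Half-densities and the KZB connection}\label{sec:KZB}

\subsection{The Hilbert spaces}

\subsubsection{Unitary parameters.}
We call a shifted level $\kappa\in\bC^\times$ and weights $\underline\lambda=(\lambda_1,\dots,\lambda_N)\in(\fh^*)^N$ \emph{unitary} if
\begin{equation}
\kappa+\bar\kappa\in k_0\bZ,\qquad \lambda_j+\bar\lambda_j\in\Lambda .
\end{equation}
This includes all imaginary $\kappa\neq0$. We fix such parameters.

If $a+\bar a\in\bZ$ and $u$ runs through the transition functions of a holomorphic line bundle, the functions $u^a\bar u^{-\bar a}$ are single-valued of modulus one and define a Hermitian line bundle. We apply this to $\cL$ with $a=\kappa/k_0$. In the same way, $\lambda_j$ defines a unitary character of $B$ and a Hermitian line bundle on the $j$-th copy of $G/B$. Let $\cE$ be the tensor product of these line bundles with the half-densities along the fibers of $Y\to T$. Thus sections of $\cE$ are twisted half-densities on $Y_0$ with values in a tensor product of unitary principal series. Since $K_{Y_0/T}^{1/2}$ has level $-h^\vee$, the holomorphic part of the twist has level $k=\kappa-h^\vee$.

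\subsubsection{Definition.}
We write $\langle f,f'\rangle_Y=\int_{Y_\tau}f\bar f'$ for sections of $\cE$. Choose a function $c\ge0$ on $Y^s_\tau$ with $\int_\bG c(\gamma y)\,d\gamma=1$. The Hilbert space $\cH_\tau=\cH_\tau(\kappa,\underline\lambda)$ consists of the $\bG$-invariant measurable sections of $\cE$ over $Y_\tau$ which have finite norm for
\begin{equation}
\langle\Phi,\Phi'\rangle=\langle c\,\Phi,\Phi'\rangle_Y .
\end{equation}
This is the space of square-integrable twisted half-densities on $Y^s_\tau/\bG$. It depends neither on $c$ nor on the stability weights.

\subsubsection{Schwartz sections.}
Following \cite{BK}, the test vectors on the stack are the averages
\begin{equation}
\Av f=\int_\bG\gamma f\,d\gamma,\qquad f\in C_c^\infty(Y,\cE),
\end{equation}
which we call \emph{Schwartz sections}. The support of $f$ may meet the unstable locus, so convergence is not obvious. It is proved in Theorem \ref{thm:L2}.

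Neither $\cH_\tau$ nor the Schwartz sections depend on how a given open substack is presented as a quotient by a reductive group. Indeed, the fiber product of two presentations is a torsor over each, and integration along the fibers of a torsor maps test sections onto test sections.

\subsection{The connection}

\subsubsection{The holomorphic part.}\label{sec:hol}
The Segal--Sugawara construction assigns to each holomorphic vector field $v$ on $T$, $\cO_T$-linearly, a holomorphic twisted differential operator $\nabla_v$ of level $k$ on $Y_0$. It has the following properties.
\begin{itemize}
\item[(K1)] In local product coordinates, $\nabla_v-v$ is a vertical operator of order two. Its principal symbol is $\kappa^{-1}$ times a linear function of the quadratic differential $(\varphi,\varphi)$.
\item[(K2)] $\nabla_v$ commutes with $\bG$.
\item[(K3)] The curvature $[\nabla_v,\nabla_w]-\nabla_{[v,w]}$ is a function on $T$.
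\end{itemize}
See \cite[Theorem 1.2.1 and Section 1.2.2]{BZF}, whose construction is infinitesimal and applies to every form of $G$, as well as \cite{Fe} and \cite[Section 3.2.6]{AFW}. We let $\nabla_v$ act on sections of $\cE$ through the factor $Y_0$. Its action on invariant sections is independent of the auxiliary points and coordinates, up to adding a scalar one-form on $T$.

\subsubsection{The unitary completion.}
We define $\nabla_{\bar v}$ by
\begin{equation}\label{eq:metric}
v\langle f,f'\rangle_Y=\langle\nabla_vf,f'\rangle_Y+\langle f,\nabla_{\bar v}f'\rangle_Y .
\end{equation}
In genus zero, this gives the second half of \eqref{eq:KZ}. The operator $\nabla_{\bar v}$ is antiholomorphic, so it commutes with all $\nabla_w$. Hence the curvature of $\nabla$ is a closed imaginary two-form on the base. As the Teichm\"uller space $\cT$ is contractible, we may add imaginary scalar one-forms so that $\nabla$ is globally defined and flat over $\cT$. We do so from now on, identifying small open subsets of $T$ and $\cT$. Two such normalizations differ by a gauge transformation $\cT\to\mathrm U(1)$.

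\subsubsection{Solutions.}\label{sec:solutions}
A \emph{solution} is a family $\Psi(\tau)\in\cH_\tau$ of locally bounded norm such that, for every Schwartz section $s$ in every chart, the function $\langle s,\Psi\rangle$ is continuously differentiable and
\begin{equation}\label{eq:solution}
d\langle s,\Psi\rangle=\langle\nabla s,\Psi\rangle .
\end{equation}
By \eqref{eq:unfold} below, this says that $\Psi$ is weakly continuous in $\tau$ and satisfies $\nabla\Psi=0$ as a distribution on the whole stack.

\section{Square integrability}\label{sec:L2}

Assumption (A) is not needed in this section. For $\gamma\in G$, let $|\gamma|\ge1$ be the operator norm of $\bigwedge^\bullet\Ad(\gamma)$ for a metric invariant under a maximal compact subgroup. For $\gamma\in\bG$, put $|\gamma|=\max_j|\gamma_j|$. This is a proper function on $\bG$.

\subsection{Degenerating isomorphisms}

\subsubsection{Setup.}
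The variety $\cR=Y_0\times\bG$ has two maps $y$ and $y'=\gamma y$ to $Y_0$. Let $dy$ and $dy'$ be the pull-backs of local generators of $K_{Y_0/T}$, and let $d\gamma$ be an invariant volume form. Put
\begin{equation}
\eta=(dy\wedge d\gamma)\otimes(dy'\wedge d\gamma)\in K_{\cR/T}^{\otimes2}.
\end{equation}

Let $R$ be the local ring of a prime divisor in a smooth complex variety, with fraction field $F$. Consider a point of $\cR(F)$ for which both $y$ and $y'$ extend to $R$-points. These define a curve $X_R$, two $G$-bundles $E,E'$ on it, and an isomorphism $u$ between them over $X_F$, whose value at $z_j$ is $\gamma_j$. Let $p\ge0$ be the order of the pole of $\bigwedge^\bullet\Ad(u)$ along the special fiber, and let $p_j\ge0$ be that of $\bigwedge^\bullet\Ad(\gamma_j)$. Finally, let $\Theta$ be the $R$-module of derivations of $R$ which preserve the maximal ideal and vanish on $\cO_T$. Each $\delta\in\Theta$ defines a vertical tangent vector of $\cR$ at the given $F$-point.

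\subsubsection{Lemma.}\label{lem:valuation}
In this situation, the following holds.
\begin{enumerate}
\item We have $p_j\le p$ for all $j$. If $p=0$, then $\gamma\in\bG(R)$.
\item For $\delta_1,\dots,\delta_n\in\Theta$, where $n=\dim\cR/T$, we have
\begin{equation}\label{eq:valuation}
\ord\eta(\delta_1,\dots,\delta_n)+\sum_{j=1}^Np_j\ \ge\ (2g-2+N)\,p .
\end{equation}
\end{enumerate}

\subsubsection{Proof of Lemma \ref{lem:valuation} Part 1.}
Equip $\ad E\oplus\ad E'$ with the difference of the two Killing forms. The graph of $\Ad(u)$ is a rational section of the Grassmannian of maximal isotropic subspaces. Its Pl\"ucker coordinates are the entries of $\bigwedge^\bullet\Ad(u)$. We resolve this section by successively blowing up its base points $x_a$, and obtain a regular surface $\pi\colon\widetilde X\to X_R$.

Let $d_a$ be the residue degree of $x_a$, let $D_a$ be the total transform of its exceptional curve, and let $m_a$ be the multiplicity of the Pl\"ucker system at $x_a$. On each component of the isotropic Grassmannian, the Pl\"ucker coordinates are quadratic forms in the spinor coordinates. At a base point all spinor coordinates vanish, so
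\begin{equation}\label{eq:mult}
m_a\ge2 .
\end{equation}
On $\widetilde X$, the Pl\"ucker coordinates generate $\cO(\Delta)$, where $\Delta=p\,\pi^*X_0-\sum_am_aD_a$ and $X_0$ is the special fiber. Intersecting with the strict transform of $z_j$ gives
\begin{equation}\label{eq:pj}
p_j=p-\sum_{a\in I_j}m_a,
\end{equation}
where $I_j$ indexes the centers lying on a strict transform of $z_j$. Hence $p_j\le p$. If $p=0$, then $\Ad(\gamma_j)$ is integral, and so is $\gamma_j$ because $G\to\Ad(G)$ is finite. \qed

\subsubsection{Proof of Lemma \ref{lem:valuation} Part 2.}
Use $u$ to regard $\fa=\pi^*\ad E$ and $\fa'=\pi^*\ad E'$ as subsheaves of one bundle on $X_F$. The resolved graph is a subbundle of $\fa\oplus\fa'$ isomorphic to $\ff=\fa\cap\fa'$, with quotient $\fa+\fa'=\ff^\vee$. In particular, both sheaves are locally free, and $\det\ff=\cO(-\Delta)$.

\emph{Step 1: an Euler characteristic.} For a sheaf supported on the special fiber, $\chi$ denotes the alternating sum of the lengths of its cohomology. The sheaf $\fq=\ff^\vee/\ff$ has cycle $2\Delta$ and satisfies $\mathcal Ext^1(\fq,\cO)\cong\fq$. Let $K=\pi^*K_{X_R/R}+\sum_aD_a$ be the relative canonical class. Duality gives $\chi(\fq(K))=-\chi(\fq)$, while $\chi(\fq(K))-\chi(\fq)=2K\cdot\Delta$. Since $\ff^\vee/\fa\cong\fa'/\ff$, we obtain
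\begin{equation}\label{eq:euler}
-\chi(\fa/\ff)-\chi(\fa'/\ff)=-\chi(\fq)=K\cdot\Delta=(2g-2)p+\sum_am_ad_a .
\end{equation}

\emph{Step 2: lifting derivations.} A derivation $\delta\in\Theta$ acts on $X_R=X\times_T\operatorname{Spec}R$ through the second factor. It is tangent to the special fiber and to the sections $z_j$. If it preserves the maximal ideal of a center, it lifts to the blow-up, where it is tangent to all components of the special fiber and to the strict transforms of the sections. Let $\Theta_0\subset\Theta$ consist of the derivations which successively preserve all centers.

At $x_a$, one local parameter can be taken to define a component of the special fiber. Preserving $x_a$ is therefore a single $R$-linear condition with values in the residue field of $x_a$. If $a$ lies in $I=I_1\sqcup\dots\sqcup I_N$, the other parameter can be taken to define a section, and the condition is vacuous. Thus
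\begin{equation}\label{eq:index}
\operatorname{length}(\Theta/\Theta_0)\le\sum_{a\notin I}d_a .
\end{equation}

\emph{Step 3: the Kodaira--Spencer class.} Put $\fk=\bigoplus_{j=1}^r\ad E|_{z_j}$, and define $\fk'$ likewise. The complex $[\ff\to\fk\oplus\fk']$ on $\widetilde X$, given by restriction to the sections and placed in degrees $0$ and $1$, has a single non-zero hypercohomology module $M$, in degree $1$. The vector space $M\otimes F$ is the vertical tangent space of $\cR$. We claim that the tangent vector defined by $\delta\in\Theta_0$ lies in the image of $M$.

Locally on $\widetilde X$, lift $\delta$ to invariant derivations of $\pi^*E$ and $\pi^*E'$. Their difference is a section of the adjoint bundle over the generic fiber. Let $w$ be a local equation of a component of the special fiber. \'Etale locally at the generic point of this component, the Cartan decomposition gives trivializations in which $u=w^\nu$ for a cocharacter $\nu$. The lifts defined by these trivializations differ by $\nu\,\delta(w)/w$, which is regular. So the difference of any two lifts lies in $\fa+\fa'$ in codimension one, and hence everywhere, as this sheaf is locally free.

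We may therefore correct the local lifts until they agree. On overlaps, such common lifts differ by sections of $\ff$. Applied to the two trivializations at the $z_j$, they give elements of $\fk\oplus\fk'$. These data form a cocycle for $M$ which represents the tangent vector over $F$. This proves the claim.

\emph{Step 4: determinants.} We have $\det M=\det R\Gamma(\ff)^{-1}\otimes\det\fk\otimes\det\fk'$. This lattice contains the top exterior power of the image of $M$ in $M\otimes F$. The form $dy\wedge d\gamma$ is a generator on the lattice obtained by replacing $\ff$ with $\fa$, so it has order $-\chi(\fa/\ff)$ on $\det M$. Likewise $dy'\wedge d\gamma$ has order $-\chi(\fa'/\ff)$. On elements of $\Theta_0$, the order of $\eta$ is thus at least \eqref{eq:euler}. Passing to $\Theta$ lowers this bound by at most twice \eqref{eq:index}. Using \eqref{eq:mult} and \eqref{eq:pj}, we find
\[
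\ord\eta(\delta_1,\dots,\delta_n)\ge(2g-2)p+\sum_{a\in I}m_a+\sum_{a\notin I}(m_a-2)d_a\ge(2g-2)p+\sum_{j=1}^N(p-p_j).
\]
This is \eqref{eq:valuation}. \qed

\subsection{Norms of Schwartz sections}

\subsubsection{Theorem.}\label{thm:L2}
For $f,f'\in C_c^\infty(Y,\cE)$, the integral $\int_\bG\langle\gamma|f|,|f'|\rangle_Y\,d\gamma$ converges uniformly in $\tau$. Consequently:
\begin{enumerate}
\item The average $\Av f$ converges in $L^1_{\mathrm{loc}}(Y_\tau)$ and lies in $\cH_\tau$ for every $\tau$. The function
\begin{equation}\label{eq:rieffel}
\langle\Av f,\Av f'\rangle=\int_\bG\langle\gamma f,f'\rangle_Y\,d\gamma
\end{equation}
is continuous in $\tau$.
\item Every $\Phi\in\cH_\tau$ is locally integrable on $Y_\tau$. With $C_f$ independent of $\tau$, we have
\begin{equation}\label{eq:unfold}
\langle\Av f,\Phi\rangle=\langle f,\Phi\rangle_Y,\qquad\langle|f|,|\Phi|\rangle_Y\le C_f\|\Phi\| .
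\end{equation}
\end{enumerate}

\subsubsection{Proof of Theorem \ref{thm:L2}.}
We bound $|f|$ and $|f'|$ by the product of a test half-density $f_0\ge0$ on $Y_0$ with the half-densities on the factors $G/B$ that are invariant under the maximal compact subgroup. The matrix coefficient of such a half-density is Harish-Chandra's function $\Xi$. It satisfies $\Xi(\gamma)\le C_\epsilon|\gamma|^{\epsilon-1}$ for all $\epsilon>0$; see \cite[Proposition 7.15]{Kn}. It suffices to show that
\[
V_i(\tau)=\int_{2^i\le|\gamma|<2^{i+1}}\langle\gamma f_0,f_0\rangle_{Y_0}\prod_{j=1}^N\Xi(\gamma_j)\,d\gamma
\]
decays exponentially in $i$, uniformly in $\tau$. We first prove that, for every $\ell\ge1$,
\begin{equation}\label{eq:moments}
\int_TV_i^\ell\le C_\ell\,2^{-i\ell/2}.
\end{equation}

Let $\cR^\ell$ be the $\ell$-fold fiber power of $\cR$ over $T$, with factors indexed by $b$, and let $d\tau$ be a local holomorphic volume form on $T$. For \eqref{eq:moments} it is enough that the density
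\begin{equation}\label{eq:density}
|d\tau|^2\prod_{b=1}^\ell\Big(|\eta^{(b)}|\,|\gamma^{(b)}|^{3/4}\prod_{j=1}^N|\gamma^{(b)}_j|^{-1}\Big)
\end{equation}
be integrable on the preimage in $\cR^\ell$ of any compact subset of $(Y_0\times_TY_0)^\ell$.

By resolution of singularities, $\cR^\ell$ is the complement of a normal crossings divisor in a smooth variety which is proper over $(Y_0\times_TY_0)^\ell$. We may assume that the entries of each $\bigwedge^\bullet\Ad(\gamma_j^{(b)})$ generate an invertible fractional ideal there. Near the boundary $\prod_aw_a=0$, the density \eqref{eq:density} is then bounded by $\prod_a|w_a|^{e_a-2}$ times a smooth density. Here $e_a$ is the order of \eqref{eq:density} on a basis of logarithmic vector fields at the generic point of $w_a=0$.

Choose this basis adapted to the filtration by the kernels of the projections to $T,\cR^1,\dots,\cR^\ell$. The determinants are then block triangular. The block of $d\tau$ is regular, and Lemma \ref{lem:valuation} applies to each of the other blocks. Hence
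\[
e_a\ge\big(2g-2+N-\tfrac34\big)\sum_bp^{(b)} .
\]
If all $p^{(b)}$ were zero, Part 1 of the lemma would place the generic point of $w_a=0$ inside $\cR^\ell$. So $e_a>0$, which proves \eqref{eq:moments}.

The action of $\bG$ is algebraic. Its derivatives at $(\gamma,y)$, for $y$ and $\gamma y$ in a compact set, are therefore bounded polynomially in $|\gamma|$. Hence $V_i$ and its Lipschitz constant are $O(2^{Li})$ for some $L$. If $v_i=\sup V_i$, then $V_i\ge v_i/2$ on a ball of radius comparable to $v_i2^{-Li}$. With $d=\dim_\bR T$, the bound \eqref{eq:moments} gives $v_i^{\ell+d}\le C'_\ell\,2^{i(Ld-\ell/2)}$. Taking $\ell$ large, we get $v_i=O(2^{-i/4})$.

This proves uniform convergence. Parts 1 and 2 follow from Fubini's theorem and the Cauchy--Schwarz inequality. \qed

\subsubsection{Remark.}\label{rem:L2}
By \eqref{eq:unfold}, the values of Schwartz sections are dense in $\cH_\tau$. By (K2), we have $\nabla\Av f=\Av\nabla f$ as distributions. Thus $\nabla$ acts on Schwartz sections, and by \eqref{eq:metric} and \eqref{eq:rieffel} it is compatible with their inner product.

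\section{Main results}\label{sec:results}

We now assume (A). As before, the parameters $(\kappa,\underline\lambda)$ are unitary.

\subsection{Unitary parallel transport}

\subsubsection{Theorem.}\label{thm:main}
Let $\tau_0\in\cT$.
\begin{enumerate}
\item For every $\psi\in\cH_{\tau_0}$, there is exactly one solution $\Psi$ on $\cT$ with $\Psi(\tau_0)=\psi$.
\item For every $\tau\in\cT$, the map $\cH_{\tau_0}\to\cH_\tau$, $\psi\mapsto\Psi(\tau)$, is unitary.
\item The Hilbert space of solutions carries a unitary projective representation $\varrho_{\kappa,\underline\lambda}$ of the pure mapping class group.
\end{enumerate}
We deduce this from Proposition \ref{prop:key}, whose proof requires some preparation.

\subsubsection{Semiclassical operators.}
Fix a chart and a smooth map from a torus $\Sigma=\bR^d/\bZ^d$ to a small ball in $T$. Put $\cY=\Sigma\times_TY$. We keep the notation $\cE,\nabla,Z,Z^s,\beta$ for the pull-backs, and write $\langle\,,\rangle_\cY$ for the pairing integrated over all of $\cY$. Let
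\[
\mathbf H=\int^\oplus_\Sigma\cH_\sigma\,d\sigma,\qquad\mathbf S=\Av C_c^\infty(\cY,\cE).
\]
By Theorem \ref{thm:L2}, $\mathbf S$ is a dense subspace of $\mathbf H$. For a constant vector field $\xi$ on $\Sigma$, the operator $\nabla_\xi$ preserves $\mathbf S$ and is skew-symmetric on it.

Let $\cU\subset T^*(\cY/\Sigma)$ be the complement of $Z\setminus Z^s$. It is open and invariant under $\bG$ and scaling. By (P), the moment map is a submersion along $Z^s=Z\cap\cU$. For $a\in C_c^\infty(\cU)$, the average
\[
a^\natural(\zeta)=\int_\bG a(\gamma\zeta)\,d\gamma
\]
is a smooth function on $Z^s$.

Let $\cA$ be the algebra of semiclassical pseudodifferential operators $A=(A_h)_{0<h\le1}$ along the fibers of $\cY\to\Sigma$ which are smooth in $\sigma$, have kernels supported in a compact set, and have compact microsupport in $\cU$. Locally, and up to a smooth kernel of size $O(h^\infty)$, we have $A_h=a(\sigma,y,-ih\partial_y;h)$ with $a\sim a_0+ha_1+\cdots$ supported in a compact subset of $\cU$. We use the standard symbol calculus \cite{Zw}. The kernel of $A_h$ is $O(h^{-n})$, where $n$ is now the real dimension of the fibers. By \eqref{eq:unfold},
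\begin{equation}\label{eq:tempered}
\|A_h\Phi\|_\cY=O(h^{-n})\qquad(\Phi\in\mathbf H),
\end{equation}
and remainders of size $O(h^\infty)$ remain of that size when applied to $\Phi$.

\subsubsection{Lemma.}\label{lem:micro}
Let $A\in\cA$ have principal symbol $a$.
\begin{enumerate}
\item If $a^\natural=0$, there is $A'\in\cA$ with $\langle A_h\Phi,\Phi'\rangle_\cY=h\langle A'_h\Phi,\Phi'\rangle_\cY$ for all $\Phi,\Phi'\in\mathbf H$.
\item Let $J\in\cA$ be elliptic at some point of every $\bG$-orbit in $Z^s\cap\{\beta\le1\}$. Then there are constants $C,Q>1$ such that, for all $\Phi,\Phi'\in\mathbf H$,
\[
|\langle A_h\Phi,\Phi'\rangle_\cY|\le C\,\|J_{h/Q}\Phi\|_\cY\,\|J_{h/Q}\Phi'\|_\cY+O(h^\infty).
\]
\end{enumerate}

\subsubsection{Proof of Lemma \ref{lem:micro} Part 1.}
By (P), we can choose $A''\in\cA$ whose principal symbol $c$ satisfies $c^\natural=1$ on $Z\cap\supp a$. We can also choose a compact set $\Gamma\subset\bG$ containing every $\gamma$ which moves a point of $Z\cap\supp a$ into $\supp c$. Put
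\[
A^\gamma=A\,\gamma^{-1}A''\gamma,\qquad \widetilde A=A-\int_\Gamma\big(A^\gamma-\gamma A^\gamma\gamma^{-1}\big)\,d\gamma .
\]
Since $\Phi$ and $\Phi'$ are invariant, $A$ and $\widetilde A$ have the same matrix element. The two terms of the integrand have principal symbols $a(\zeta)c(\gamma\zeta)$ and $a(\gamma^{-1}\zeta)c(\zeta)$. On $Z^s$, the principal symbol of $\widetilde A$ is therefore $a-ac^\natural+a^\natural c=0$.

Let $L_j$ be the first order operators by which a real basis of $\operatorname{Lie}\bG$ acts. The symbols of $-ihL_j$ are the components of the moment map, which cut out $Z^s$ transversally in $\cU$. Hence $\widetilde A=\sum_jA_j\,hL_j+hA'$ with $A_j,A'\in\cA$. As $L_j\Phi=0$, the claim follows. \qed

\subsubsection{Proof of Lemma \ref{lem:micro} Part 2.}
Choose $A'\in\cA$ microlocally equal to the identity near the microsupport of $A$, so that $A=A'^*AA'+O(h^\infty)$. Choose $Q$ such that $\beta\le Q^2$ on the microsupport of $A'$. As an operator with semiclassical parameter $h$, the family $J_{h/Q}$ has principal symbol $b(\zeta/Q)$, where $b$ is that of $J$. It is thus elliptic somewhere on every orbit in $Z^s\cap\{\beta\le Q^2\}$.

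Away from $Z$, one of the $hL_j$ is elliptic. The microsupport of $A'$ is therefore covered by the elliptic sets of the $hL_j$ and of finitely many conjugates of $J_{h/Q}$. A partition of unity and elliptic parametrices give
\[
A'=\sum_iA_i\,\gamma_iJ_{h/Q}\gamma_i^{-1}+\sum_jA'_j\,hL_j+O(h^\infty),\qquad A_i,A_j'\in\cA .
\]
Elements of $\cA$ are uniformly bounded on $L^2(\cY)$, and $\bG$ acts unitarily and fixes $\Phi$. So $\|A'_h\Phi\|_\cY\le C\|J_{h/Q}\Phi\|_\cY+O(h^\infty)$, and likewise for $\Phi'$. Together with \eqref{eq:tempered}, this proves the claim. \qed

\subsubsection{Proposition.}\label{prop:key}
Let $\xi,\xi'$ be constant real vector fields on $\Sigma$, possibly zero, and put
\[
D=-i\begin{pmatrix}0&\nabla_\xi-i\nabla_{\xi'}\\ \nabla_\xi+i\nabla_{\xi'}&0\end{pmatrix}.
\]
If $\omega\in\bR$ has sufficiently large absolute value, then every $\Phi\in\mathbf H\otimes\bC^2$ which satisfies $D\Phi=i\omega\Phi$ as a distribution on $\cY$ is zero. In particular, $D$ is essentially self-adjoint on $\mathbf S\otimes\bC^2$.

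\subsubsection{Proof of Proposition \ref{prop:key}.}
\emph{Step 1: the cut-off.} By (P), some $b_1\in C_c^\infty(\cU)$ is non-zero at a point of every orbit in $Z^s\cap\{\beta\le2\}$. Let $\theta$ be a smooth real function which equals $1$ on $[0,1]$ and is supported in $(-1,2)$. On $Z^s$, put
\[
b=\theta(\beta)\,b_1\big/\sqrt{(|b_1|^2)^\natural},
\]
and extend $b$ to an element of $C_c^\infty(\cU)$. Let $J\in\cA$ have principal symbol $b$. It satisfies the hypothesis of Lemma \ref{lem:micro} Part 2. The principal symbol $a=|b|^2$ of $A=J^*J$ has average $a^\natural=\theta(\beta)^2$.

\emph{Step 2: the commutator.} By (K1), $\nabla_\xi$ is locally the sum of $\xi$ and a vertical operator of order two. The principal symbol $q$ of the latter is a linear combination of quadratic Hitchin Hamiltonians and their complex conjugates. Thus $h[\nabla_\xi,A]$ lies in $\cA$ and has principal symbol $-i\{q,a\}$. The Hamiltonian vector field of $q$ commutes with $\bG$, is tangent to $Z^s$, and annihilates $\beta$ by Section \ref{sec:hitchin}. Therefore
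\[
\{q,a\}^\natural=\{q,\theta(\beta)^2\}=0 .
\]
The same holds for $\xi'$. Put $m(h)=\|J_h\Phi\|^2_\cY$. Applying Part 1 and then Part 2 of Lemma \ref{lem:micro}, we obtain
\begin{equation}\label{eq:commutator}
|\langle[D,A_h]\Phi,\Phi\rangle_\cY|\le C\,m(h/Q)+O(h^\infty),
\end{equation}
where $C$ and $Q$ depend neither on $\omega$ nor on $\Phi$.

\emph{Step 3: integration by parts.} Fix $h$. Both $f=A_h\Phi$ and $Df=[D,A_h]\Phi+i\omega f$ are square-integrable functions of $\sigma$ with values in smooth sections of fixed compact support. In local product coordinates, the $\sigma$-derivatives in $D$ have constant coefficients. After a partition of unity, convolution in $\sigma$ therefore approximates $f$ by test sections in such a way that $Df$ is approximated as well. By \eqref{eq:unfold}, the equation for $\Phi$ may be tested against $f$, so $\langle Df,\Phi\rangle_\cY=\langle f,i\omega\Phi\rangle_\cY$. This gives
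\begin{equation}\label{eq:energy}
\langle[D,A_h]\Phi,\Phi\rangle_\cY=-2i\omega\,m(h).
\end{equation}

\emph{Step 4: iteration.} If $|\omega|\ge CQ^{2n}$, then \eqref{eq:commutator} and \eqref{eq:energy} imply
\[
m(h)\le\tfrac12Q^{-2n}\,m(h/Q)+C'h\qquad(0<h\le1).
\]
Iterating $j$ times gives $m(h)\le2^{-j}Q^{-2nj}m(h/Q^j)+2C'h$. By \eqref{eq:tempered}, the first term tends to zero as $j\to\infty$. Hence $m(h)\le2C'h$, and $J_h\Phi\to0$ as $h\to0$.

On the other hand, $J_h\Phi$ converges as a distribution to $b_0\Phi$, where $b_0$ is the restriction of $b$ to the zero section. The function $b_0$ is non-zero somewhere on every orbit of stable bundles. Since $\Phi$ is invariant, it vanishes on the stable locus, and so $\Phi=0$ in $\mathbf H\otimes\bC^2$.

By \eqref{eq:unfold}, the deficiency vectors of $D$ on $\mathbf S\otimes\bC^2$ are exactly such distributional solutions. Both deficiency indices therefore vanish. \qed

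\subsubsection{Proof of Theorem \ref{thm:main}.}
We first work over a small ball in $T$ and impose \eqref{eq:solution} only in one chart.

\emph{Uniqueness.} Let $\Psi$ be a solution vanishing at some point, and pull it back along a smooth loop $\Sigma=\bR/\bZ\to T$ based at that point. Products of functions of $\sigma$ with pulled back test sections span a dense subspace of $C_c^\infty(\cY,\cE)$, so $\nabla_{\partial_\sigma}\Psi=0$ on $\cY$. Put $\Phi(\sigma)=e^{-\omega\sigma}\Psi(\sigma)$ for $0\le\sigma\le1$. As $\Psi$ is weakly continuous and vanishes at both ends, $\nabla_{\partial_\sigma}\Phi=-\omega\Phi$ holds over the whole circle. Proposition \ref{prop:key}, applied to $(\Phi,\Phi)$ with $\xi'=0$, shows that $\Phi=0$. By weak continuity, $\Psi$ vanishes at every point of the loop.

\emph{Strong commutativity.} Now let $d=\dim_\bR T$, and choose $\Sigma\to T$ so that it maps a ball $\Sigma_0\subset\Sigma$ diffeomorphically onto a neighborhood of $\tau_0$. The symmetric operators $P_j=-i\nabla_{\partial/\partial\sigma_j}$ commute on $\mathbf S$. By Proposition \ref{prop:key}, each of them is essentially self-adjoint, and the closures of $P_j+iP_l$ and $P_j-iP_l$ are adjoint to each other. Since
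\[
\|(P_j\pm iP_l)s\|^2=\|P_js\|^2+\|P_ls\|^2\qquad(s\in\mathbf S),
\]
these closures are normal. Their real and imaginary parts commute strongly. Hence the closures of $P_1,\dots,P_d$ generate a unitary representation of $\bR^d$ on $\mathbf H$.

\emph{Existence and unitarity.} Multiplication by $e^{2\pi i\sigma_j}$ preserves $\mathbf S$ and shifts $P_l$ by $2\pi\delta_{jl}$. So this representation and the action of $L^\infty(\Sigma)$ form a system of imprimitivity. By Mackey's theorem \cite{Ma}, it is induced from a unitary representation of $\bZ^d$ on a Hilbert space $V$. In particular, there is an $L^\infty(\Sigma_0)$-linear unitary map
\[
I\colon\mathbf H|_{\Sigma_0}\to L^2(\Sigma_0,V)
\]
which carries $\nabla$ to the trivial connection.

For a Schwartz section $s$, all derivatives of $Is$ are square integrable, so $Is$ is smooth. The equality $\langle Is(\sigma),Is'(\sigma)\rangle=\langle s(\sigma),s'(\sigma)\rangle$ holds almost everywhere. By Theorem \ref{thm:L2}, both sides are continuous, so it holds everywhere. Thus $s(\sigma)\mapsto Is(\sigma)$ extends to an isometry $I_\sigma\colon\cH_\sigma\to V$ for every $\sigma\in\Sigma_0$.

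For $v\in V$, the family $\Psi(\sigma)=I_\sigma^*v$ is a solution, because $\langle s,\Psi\rangle=\langle Is,v\rangle$. If $I_\sigma^*v=0$ for one $\sigma$, then $\Psi=0$ by uniqueness. In that case the constant function $v$ is orthogonal to a dense subspace of $L^2(\Sigma_0,V)$, so $v=0$. Hence every $I_\sigma$ is unitary. This proves Parts 1 and 2 near $\tau_0$.

\emph{Globalization.} For fixed $\mathfrak B$, the solutions form a local system of Hilbert spaces on $\cT$, which is trivial because $\cT$ is simply connected. A solution for a larger substack is also one for $\mathfrak B$. By uniqueness, the solution with a given initial value does not depend on $\mathfrak B$, and so it satisfies \eqref{eq:solution} in every chart.

Finally, all data are pulled back from $\mathcal M_{g,N}$. The mapping class group therefore acts unitarily on the family $(\cH_\tau)$, preserves Schwartz sections, and preserves $\nabla$ up to a gauge transformation $\cT\to\mathrm U(1)$. That transformation is unique up to a constant, which gives Part 3. \qed

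\subsection{Hecke modifications as unitary equivalences}

The extended affine Weyl group $\widetilde W=\Lambda^\vee\rtimes W$ acts on weights at shifted level $\kappa$ by
\begin{equation}\label{eq:affine}
(\nu,w)\cdot\lambda=w\lambda+\kappa\nu .
\end{equation}

\subsubsection{Theorem.}\label{thm:hecke}
Let $N\ge1$, and let $\underline\lambda'$ lie in the $\widetilde W^N$-orbit of $\underline\lambda$. Then Hecke correspondences at the marked points induce unitary operators
\[
\cH_\tau(\kappa,\underline\lambda)\to\cH_\tau(\kappa,\underline\lambda')
\]
which intertwine the parallel transports up to phases. The projective representations $\varrho_{\kappa,\underline\lambda}$ and $\varrho_{\kappa,\underline\lambda'}$ are unitarily equivalent.

\subsubsection{Proof of Theorem \ref{thm:hecke}.}
It suffices to change one weight $\lambda_j$ by a generator of $\widetilde W$. Let $\mathbf B\subset G(\cK)$ be the Iwahori subgroup, and let hats denote preimages in $\widehat G$. The twist at $z_j$ is given by the unitary character $\chi=(\kappa,\lambda_j)$ of $\widehat{\mathbf B}$, which factors through $\bC^\times\times H$. The action of $\widetilde W$ on such characters by conjugation has the orbits \eqref{eq:affine}.

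On the moduli of bundles with a formal trivialization at $z_j$, the KZB operators come from the differences $L_n-S_n$ of the geometric and Segal--Sugawara generators of the Virasoro algebra \cite{BZF}. These differences commute with $\widehat\fg$. By \cite[Lemma 4.2.3]{AFW},
\[
\Ad(t^\nu)S_n=S_n+\nu t^n+\tfrac k2(\nu,\nu)\delta_{n,0},
\]
and the same formula holds for $L_n$ up to a scalar. Hence $\nabla$ commutes with all of $\widehat G$ up to scalar one-forms.

An element of length zero in $\widetilde W$ is represented by some $n\in\widehat G$ normalizing $\widehat{\mathbf B}$. Regluing by $n$ is the minuscule Hecke modification at $z_j$ in the direction of the parabolic structure. It is an automorphism of $\Bun$ which exchanges the twists $\chi$ and $n\chi$. Pull-back of half-densities is unitary, preserves Schwartz sections, and intertwines the connections projectively.

For a simple affine reflection $w$, let $\mathbf P\supset\mathbf B$ be the corresponding minimal parahoric subgroup and $\mathbf P^+$ its pro-unipotent radical. Define $Y_{\mathbf P}$ like $Y$, but with a $\mathbf P^+$-level structure at $z_j$ in place of the trivialization and the flag. Then $\Bun$ is exhausted by the quotients
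\[
(Y_{\mathbf P}\times\mathbf P/\mathbf B)\big/\big(\mathbf P/\mathbf P^+\times G^{r-1}\big).
\]
In this presentation, a test section is a test section on $Y_{\mathbf P}$ with values in the smooth vectors of the unitary principal series $\operatorname{Ind}\chi$ of $\widehat{\mathbf P}/\mathbf P^+$. The connection acts only along $Y_{\mathbf P}$, since it commutes with $\widehat{\mathbf P}$.

The group $\widehat{\mathbf P}/\mathbf P^+$ is complex reductive of semisimple rank one. Hence $\operatorname{Ind}\chi$ and $\operatorname{Ind}w\chi$ are irreducible and unitarily equivalent \cite[Chapter II]{Kn}. An equivalence $U_w$ is given by the normalized intertwining integral over the Hecke line $\mathbf P/\mathbf B\cong\mathbb P^1$, and it is an isomorphism on smooth vectors. By \eqref{eq:rieffel}, the assignment
\[
\Av f\mapsto\Av\,(1\otimes U_w)f
\]
is well defined and isometric. It is bijective on Schwartz sections and intertwines the connections projectively.

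In both cases, the operator is independent of the formal coordinate at $z_j$ up to a phase; in the second case this follows from Schur's lemma. It therefore commutes projectively with the mapping class group. After adjusting its phase as a function of $\tau$, it preserves \eqref{eq:solution}. The claim now follows from Theorem \ref{thm:main}. \qed

\subsubsection{Outlook.}
For $\kappa=is$, Theorem \ref{thm:hecke} reduces the label of a marked point to an element of
\[
\big(\Lambda\times\fh_\bR/s\Lambda^\vee\big)/W .
\]
The continuous parameter of the principal series has become periodic, as it is for complex quantum groups \cite{VY}. This suggests a Drinfeld--Kohno theorem for $\varrho_{\kappa,\underline\lambda}$, which we have not proved. For closed surfaces outside (A), Theorem \ref{thm:L2} remains valid, but $\bG$ does not act properly at strictly semistable Higgs bundles, and the construction of the cut-off $J$ breaks down there.

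\section{Explicit calculations for $G=\mathrm{PGL}_2(\bC)$}\label{sec:explicit}

\subsection{The projective line}

\subsubsection{The equations.}
Let $X=\mathbb P^1$ and $N\ge4$. Let $\kappa$ and $a_j=\lambda_j(\alpha^\vee)$ be imaginary, where $\alpha^\vee$ is the simple coroot. We place $z_1,z_N$ at $0,\infty$ and, on the trivial bundle, the corresponding flags at $x_1=0$ and $x_N=\infty$. The indices $i,j$ now run from $2$ to $N-1$. Put
\[
e_j=\partial_{x_j},\qquad h_j=-2x_j\partial_{x_j}+a_j-1,\qquad f_j=-x_j^2\partial_{x_j}+(a_j-1)x_j .
\]
The summand of $\cH_\tau$ belonging to bundles of even degree consists of functions with
\[
\Psi(cx)=|c|^{\,a_1-a_N+\sum_j(a_j-1)}\,\Psi(x),\qquad\text{so that}\quad\sum_jh_j\Psi=(a_N-a_1)\Psi .
\]
It is a space of square-integrable twisted half-densities on $\mathbb P^{N-3}$. The Ward identities give $\Omega_{i1}=-f_i\sum_je_j+\frac12(a_1-1)h_i$. Up to a scalar term, the first half of \eqref{eq:KZ} becomes
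\begin{equation}\label{eq:trig}
\kappa z_i\partial_{z_i}\Psi=\Big(\frac{a_1+a_N}4\,h_i+\sum_{j\ne i}r_{ij}\Big)\Psi,\qquad
r_{ij}=\frac{z_ie_if_j+z_jf_ie_j+\frac14(z_i+z_j)h_ih_j}{z_i-z_j}.
\end{equation}
Theorem \ref{thm:main} provides a unitary propagator for this system and its antiholomorphic partner. The boundary conditions are fixed by requiring the equations also near the non-trivial bundles.

\subsubsection{Hecke modifications.}
Modifying at both $0$ and $\infty$ preserves the even component. As in \cite[Section 6]{AFW}, the result is a coordinate transformation:
\begin{equation}
(U\Psi)(x)=\prod_j\Big|\frac{x_j^2}{z_j}\Big|^{a_j-1}\,\Psi\Big(\frac{z_2}{x_2},\dots,\frac{z_{N-1}}{x_{N-1}}\Big).
\end{equation}
The modulus of the prefactor is the square root of the real Jacobian, so $U$ is unitary. Differentiating gives
\[
Uh_j=-h_jU,\qquad Ue_j=z_j^{-1}f_jU,\qquad Uf_j=z_je_jU,\qquad z_j\partial_{z_j}U=U\big(z_j\partial_{z_j}-\tfrac12h_j\big).
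\]
Thus $U$ commutes with $r_{ij}$, reverses the sign of $a_N-a_1$, and replaces $a_1+a_N$ in \eqref{eq:trig} by $2\kappa-a_1-a_N$. It carries the equations for $(a_1,a_N)$ to those for $(\kappa-a_1,\kappa-a_N)$, in agreement with Theorem \ref{thm:hecke}.

\appendix
\section{Notation}
\begin{itemize}
\item $Y=Y_0\times(G/B)^N\to T$ is a chart of $\Bun$ with group $\bG=G^r$, and $\cT$ is Teichm\"uller space.
\item $Z^s\subset Z\subset T^*(Y/T)$ are the stable and all parabolic Higgs bundles, and $\beta$ is the squared size of the Hitchin map.
\item $\cE$ is the bundle of twisted half-densities. The pairings $\langle\,,\rangle_Y$ and $\langle\,,\rangle$ are the integrals over $Y_\tau$ and over $Y_\tau^s/\bG$.
\item $\Av f$ and $a^\natural$ are the $\bG$-averages of a section and of a symbol.
\end{itemize}

\end{document}
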